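\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\numberwithin{equation}{section}

\newcommand{\dimH}{\dim_{\mathrm H}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\M}{\mathcal M}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}

\title[Multifractal analysis for the Lorentz gas]{Multifractal analysis of time averages for the periodic Lorentz gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the Hausdorff dimension of the level sets of time averages of Lipschitz observables for every planar periodic Lorentz gas, with finite or infinite horizon. For each starting position, the directions with a prescribed average form a set whose dimension is given by a conditional variational principle. The dimension is full precisely on the polytope spanned by the space average and the averages over the corridors, and it jumps across every facet that does not contain the space average. As an application we describe the spectrum of asymptotic velocities, and we show that for a square lattice of discs it can be discontinuous in the interior of its domain.
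\end{abstract}

\maketitle

\section{Introduction}

The ergodic theorem gives the time average of an observable along almost every orbit. In a chaotic system many other averages occur as well, each on a set of measure zero, and multifractal analysis asks for the Hausdorff dimension of these sets. For conformal uniformly hyperbolic maps and flows the answer is classical. The dimension is the largest ratio of entropy to Lyapunov exponent among invariant measures with the given average, and for H\"older observables it depends analytically on that average \cite{BS,BaD}. The theory has been extended to maps with infinitely many branches or with parabolic points \cite{FJLR,GR,IJ,Ar}. For quotients of Birkhoff sums over countable Markov maps, Iommi and Jordan \cite{IJ} showed that the spectrum may have a flat piece and a jump.

In this paper we solve the problem for the periodic Lorentz gas, that is, for Sinai's dispersing billiards on the torus \cite{Si}. Typical orbits of this system are very well understood \cite{BSC,Yo,Ch,CM,SV}, and large deviation estimates hold near the mean \cite{MN,RY}. Blokh, Misiurewicz and Sim\'anyi \cite{BMS} studied which asymptotic velocities occur when there is one small obstacle. Baladi and Demers \cite{BD1,BD2} developed a thermodynamic formalism for geometric potentials when the horizon is finite. However, we know of no formula for the dimension of the level sets, even in that case.

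There are two difficulties. First, an orbit may pass extremely close to an obstacle without touching it. This has no effect on its Lyapunov exponent, but it prevents the orbit from being shadowed. Pesin theory and symbolic codings \cite{KS,LM} require a slow approach to the singularities, and the orbits in a level set need not satisfy any such condition. Second, when the horizon is infinite an orbit may spend most of its time in a few long flights. The first difficulty turns out to leave no trace in the answer, whereas the second changes the shape of the spectrum.

We now describe the setting.

\begin{defi}
A \emph{periodic Lorentz gas} is given by a non-empty, locally finite, $\Z^2$-invariant family of pairwise disjoint compact convex subsets of $\R^2$, called \emph{scatterers}, with $C^3$ boundaries of positive curvature. A particle moves with unit speed outside the scatterers and is reflected elastically by them. A \emph{corridor} is a maximal open strip that meets no scatterer, together with one of its two directions. The horizon is \emph{finite} if there are no corridors.
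\end{defi}

Fix a Lipschitz function $g:(\R^2/\Z^2)\times S^1\to\R^d$. Let $(q_t,u_t)$ be the position and velocity at time $t$ of the particle that starts at a point $q$ outside the scatterers with velocity $u$. We discard the trajectories that have a tangential collision or no collision at all; for a given $q$ this removes countably many directions. For $\alpha\in\R^d$ the level sets are
\[
L_q(\alpha)=\Big\{u\in S^1:\lim_{t\to\infty}\frac1t\int_0^t g(q_s,u_s)\,ds=\alpha\Big\},\qquad
L(\alpha)=\{(q,u):u\in L_q(\alpha)\}.
\]

Let $M$ be the space of collisions modulo $\Z^2$, with the usual coordinates $(r,\varphi)$ of \cite{CM}: $r$ is arc length and $\varphi\in[-\pi/2,\pi/2]$ is the angle between the outgoing velocity and the normal. Let $M^*$ be the open set of points with $|\varphi|<\pi/2$ whose ray first meets a scatterer transversally, and let $T:M^*\to M$ be the collision map. We write $\tau(x)$ for the length of the flight from $x$ to $Tx$, and $G(x)$ for the integral of $g$ along it. Denote by $\M$ the set of $T$-invariant probability measures with compact support in $M^*$. For $\nu\in\M$ let $h(\nu)$ be the entropy, and put
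\[
\lambda(\nu)=\lim_{n\to\infty}\frac1n\int\log\|DT^n\|\,d\nu,\qquad \alpha(\nu)=\frac{\int G\,d\nu}{\int\tau\,d\nu}.
\]
The closure $\cR$ of $\{\alpha(\nu):\nu\in\M\}$ is convex. With the convention $\sup\emptyset=0$, we define
\[
D(\alpha)=\lim_{\eta\to0}\ \sup\Big\{\frac{h(\nu)}{\lambda(\nu)}:\nu\in\M,\ |\alpha(\nu)-\alpha|<\eta\Big\}.
\]
Finally, let $\bar g$ be the mean of $g$ with respect to the Liouville measure of the flow. For a corridor $\Gamma$ with direction $u$, let $g_\Gamma$ be the mean of $g(\cdot,u)$ over $\Gamma$ with respect to area. There are finitely many corridors up to translation, so that
\[
E=\operatorname{conv}\{g_\Gamma:\Gamma\text{ a corridor}\}\quad\text{and}\quad P=\operatorname{conv}(E\cup\{\bar g\})
\]
are polytopes. Our first result gives the dimension of every level set.

\begin{theorem}\label{main}
For every periodic Lorentz gas, every point $q$ outside the scatterers and every $\alpha\in\R^d$ we have
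\[
\dimH L_q(\alpha)=D(\alpha).
\]
If $D(\alpha)>0$ then $\dimH L(\alpha)=2+D(\alpha)$. On $\operatorname{int}\cR\setminus E$ the function $D$ is continuous and
\[
D(\alpha)=\sup\Big\{\frac{h(\nu)}{\lambda(\nu)}:\nu\in\M,\ \alpha(\nu)=\alpha\Big\}.
\]
\end{theorem}

The second result describes the shape of the spectrum.

\begin{theorem}\label{shape}
For every periodic Lorentz gas the following hold.
\begin{enumerate}
\item $D(\alpha)=1$ if and only if $\alpha\in P$.
\item Suppose that $P$ has non-empty interior. Let $F$ be a facet of $P$ with $\bar g\notin F$, and let $F^+$ be the open half-space beyond $F$. There is a number $D_F<1$ such that $D\le D_F$ on $F^+$, and $D(\alpha)\to D_F$ as $\alpha\in F^+$ tends to any point in the relative interior of $F$. If $F^+$ meets $\cR$ then $D_F>0$.
\end{enumerate}
\end{theorem}

For $g(q,u)=u$ the time average is the asymptotic velocity $\lim q_t/t$, which vanishes for almost every trajectory.

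\begin{cor}\label{velocity}
Suppose that there are two non-parallel corridors, and let $P$ be the polygon spanned by the unit vectors along the corridors. There is $D_*<1$ such that, from every starting point, the directions with asymptotic velocity $v$ form a set of dimension $1$ if $v\in P$, and of dimension at most $D_*$ if $v\notin P$.

For discs of radius $0.36$ centred on $\Z^2$, the polygon is $\{|v_1|+|v_2|\le1\}$. Its open edges lie in the interior of $\cR$, and across them the dimension jumps from $1$ to a constant in $(0,1)$.
\end{cor}

The paper is organised as follows. Section \ref{prelim} collects the facts about billiards that we quote and compares nearby orbits. In Section \ref{regular} we introduce a class of orbit segments that can be concatenated. Section \ref{upper} proves the upper bound in Theorem \ref{main}. Its main step, Proposition \ref{trim}, extracts segments of that class from an arbitrary large family. The lower bound is proved in Section \ref{lower}, Theorem \ref{shape} in Section \ref{jump}, and Corollary \ref{velocity} in Section \ref{example}.

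\section{Preliminaries}\label{prelim}

The point $q$ is fixed from now on. Constants denoted by $C$, and those implicit in $\asymp$ and $O(\cdot)$, may depend on the scatterers, on $g$, on $q$ and on parameters already chosen, but not on the orbit or its length. We write $S_n$ for Birkhoff sums under $T$, and $\tau_{\min}>0$ for the least distance between two scatterers. Different components of $M$ are at distance at least $1$.

\subsection{The collision map}
A \emph{segment} of length $n$ is a sequence $x=(x_0,\dots,x_n)$ with $x_i\in M^*$ and $x_{i+1}=Tx_i$ for $i<n$. We write $x_i=(r_i,\varphi_i)$, $c_i=\cos\varphi_i$, $\tau_i=\tau(x_i)$ and $t_i=\tau_0+\dots+\tau_{i-1}$, and we let $\cK_i$ be the curvature at $r_i$. \emph{Flight $i$} is the flight from $x_i$ to $x_{i+1}$. Its \emph{type} is the ordered pair of scatterers that it joins, up to translation. By \cite[Chapter 2]{CM},
\begin{equation}\label{DT}
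DT(x_i)=\frac{-1}{c_{i+1}}
\begin{pmatrix}\tau_i\cK_i+c_i&\tau_i\\ \tau_i\cK_i\cK_{i+1}+\cK_ic_{i+1}+\cK_{i+1}c_i&\tau_i\cK_{i+1}+c_{i+1}\end{pmatrix}.
\end{equation}
The determinant is $c_i/c_{i+1}$, and all entries of $-DT(x_i)$ are $\asymp\tau_i/c_{i+1}$. A vector $(dr,d\varphi)$ is \emph{increasing} if $dr\,d\varphi\ge0$ and \emph{decreasing} if $dr\,d\varphi\le0$. Put
\[
J(i,j)=\|DT^{j-i}(x_i)\|\quad\text{for all }i,j,\qquad Y(i,j)=J(i,j)/c_i\quad\text{for }i\le j.
\]
For $i<j$ the entries of $DT^{j-i}(x_i)$ have a common sign and size $\asymp J(i,j)$. Together with uniform hyperbolicity \cite[Chapter 4]{CM} this gives, for some $\Lambda>1$,
\begin{equation}\label{mult}
J(i,k)\asymp J(i,j)J(j,k)\quad(i\le j\le k),\qquad J(i,j)\ge C^{-1}\Lambda^{|j-i|}.
\end{equation}
Let $w_i=(1+\tau_i)/(c_ic_{i+1})$. Since $\prod_{k=i}^{j-1}(1+\tau_k)/c_{k+1}\le C^{j-i}J(i,j)\le CJ(i,j)^C$, we have
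\begin{equation}\label{prodw}
\prod_{k=i+1}^{j-1}w_k\le CJ(i,j)^C,\qquad \prod_{k=i}^{j-1}w_k\le CY(i,j)^C.
\end{equation}

The time reversal $(r,\varphi)\mapsto(r,-\varphi)$ conjugates $T$ to $T^{-1}$ and exchanges increasing and decreasing vectors. It preserves $Y$, because $Y(i,j)=J(j,i)/c_j$.

The probability measure $\mu$ proportional to $\cos\varphi\,dr\,d\varphi$ is invariant and mixing \cite{Si,CM}. The function $\tau$ is $\mu$-integrable and $\int G\,d\mu=\bar g\int\tau\,d\mu$.

\subsection{Three known results}
We quote the following without proof. The first describes long flights; see \cite{Bl}, \cite[Section 4.10]{CM} and \cite{SV}.

\begin{prop}\label{long}
There are finitely many corridors up to translation. Every flight of sufficiently large length $\tau$ crosses a corridor $\Gamma$, from a scatterer tangent to one side to a scatterer tangent to the other. It makes an angle $O(1/\tau)$ with the direction of $\Gamma$, and $\cos\varphi=O(\tau^{-1/2})$ at both of its ends.
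\end{prop}

In particular, boundedly many types occur among the flights with length in any unit interval. Cutting a long flight into periods of $\Gamma$ exhibits $G/\tau$ as a Riemann sum for $g_\Gamma$ with error $O(1/\tau)$. Hence
\begin{equation}\label{Glong}
|G-\tau g_\Gamma|\le C.
\end{equation}
It follows that either $E=\emptyset$ and $\tau$ is bounded, or
\begin{equation}\label{distE}
\operatorname{dist}\Big(\frac{S_nG}{S_n\tau},E\Big)\le\frac{Cn}{S_n\tau}\quad\text{and}\quad
\operatorname{dist}(\alpha(\nu),E)\le\frac{C}{\int\tau\,d\nu}\quad(\nu\in\M).
\end{equation}

By an \emph{unstable curve} we mean a compact arc traced on $M$, at some collision, by a pencil of rays issued from $q$ or from a point of a scatterer, all collisions so far being transversal. \emph{Stable curves} are their time reversals. Unstable curves are graphs over $r$ with slope $\asymp1$ and uniformly bounded curvature \cite[Chapter 4]{CM}.

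\begin{prop}\label{cross}
For every $\ell>0$ there are an integer $N$ and a compact set $Q\subset M^*$ with the following property. If $U$ is an unstable curve and $S$ is a stable curve, both of length at least $\ell$, then some $y\in U$ satisfies $T^jy\in Q$ for $0\le j<N$ and $T^Ny\in S$.
\end{prop}

This is the crossing property that underlies Markov sieves and Young towers \cite{BSC,Yo,Ch}. It is read off from \cite[Sections 7.11--7.12]{CM} as follows. There are finitely many Cantor rectangles of positive measure such that every curve of either kind and of length at least $\ell$ properly crosses one of them. By mixing, for large $N$ each ordered pair of rectangles determines a closed curvilinear quadrilateral on which $T^N$ is smooth. This quadrilateral is crossed by the unstable curves that properly cross the first rectangle, and its image is crossed by the stable curves that properly cross the second. The set $Q$ is the union of the first $N$ iterates of these quadrilaterals.

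The third result is proved in \cite{MN,RY} for Young towers with exponential tails. Such towers are constructed in \cite{Yo} for finite horizon and in \cite{Ch} for infinite horizon.

\begin{prop}\label{ld}
If $f:M\to\R$ is Lipschitz and $\eta>0$, then $\mu\{|S_nf/n-\int f\,d\mu|>\eta\}$ decays exponentially in $n$.
\end{prop}

\subsection{Comparing two segments}
Two segments $x,x'$ are \emph{$\rho$-close} on an interval of indices $I$ if $|x_i-x_i'|\le\rho$ for all $i\in I$. A family is \emph{$\rho$-separated} on $I$ if no two of its members are $\rho$-close on $I$. We omit $I$ when it contains all the indices.

Given a large number $A$, call flight $i$ \emph{exceptional} if $w_i>A$. Its \emph{entry} then consists of its type and the integers $\lfloor\log c_i\rfloor$ and $\lfloor\log c_{i+1}\rfloor$. The \emph{record} of a segment is the list of its exceptional flights with their entries. We first show that there are few records.

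\begin{lemma}\label{records}
Let $\sigma,K>0$, and consider segments of length $n$ with $t_n\le Kn$. If $A$ is large enough, then
\[
\sum_{\text{\rm records}}\ \sup Y(0,n)^{-\sigma}\le C,
\]
where the supremum is over such segments with the given record.
\end{lemma}

\begin{proof}
Let $\beta=\sigma\log\Lambda/(4K)$. By \eqref{mult} and \eqref{prodw} there is $\sigma'>0$ with
\[
Y(0,n)^{-\sigma}\le C\Lambda^{-\sigma n/4}\prod_{i\text{ exceptional}}w_i^{-\sigma'}e^{-\beta\tau_i}.
\]
Let $\Sigma_A$ be the sum over all entries of the supremum of $w^{-\sigma'}e^{-\beta\tau}$. There are $O(m^2)$ types with $\tau\le m$, and the sums over the two integers are geometric, so $\Sigma_A=O(A^{-\sigma'/2})$. The sum in the statement is at most $C\Lambda^{-\sigma n/4}(1+\Sigma_A)^n$.
\end{proof}

Segments with the same record behave almost as if the map were smooth.

\begin{lemma}\label{two}
Let $0<\epsilon\le1/2$, let $A$ be large enough, and then let $\rho$ be small enough. Suppose that $x$ and $x'$ have the same record, and let $i\le j$.
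\begin{enumerate}
\item[(a)] We have $|x_j-x_j'|\le CJ(i,j)^{1+\epsilon}|x_i-x_i'|$.
\item[(b)] If $x,x'$ are $2\rho$-close on $[i,j]$ and $x_i'-x_i$ is increasing, then $|x_i-x_i'|\le CJ(i,j)^{\epsilon-1}$.
\item[(c)] Suppose that $x,x'$ are $2\rho$-close on $[i,j]$, and that $x_j,x_j'$ are within vertical distance $\eta$ of the graph of a non-increasing function $\varphi(r)$, defined on at most half of the boundary of a scatterer. Then $|x_j-x_j'|\le C(\eta+\Lambda^{-(j-i)/2})$.
\end{enumerate}
\end{lemma}

\begin{proof}
For two scatterers $O\ne O'$, let $\Omega$ be the set of $(r,\varphi)$ on $O$ with $|\varphi|<\pi/2$ whose ray meets the interior of $O'$. Ignoring the other scatterers defines $T$ on all of $\Omega$, and \eqref{DT} remains valid. The $r$-coordinates of $\Omega$ omit an arc of $\partial O$ whose length is bounded below. Over the remaining arc, $\Omega$ is the region between two non-increasing graphs, because the rays tangent to $O'$ form curves of slope $-\cK-\cos\varphi/\tau$. By \eqref{DT}, the level curves of $\varphi\circ T$ have negative slope of size $\asymp1$, and they run from $\varphi=\pi/2$ to $\varphi=-\pi/2$.

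Let $y,y'\in\Omega$ be close. If $y'-y$ is increasing, the straight path between them lies in $\Omega$. In general we can follow the level curve through $y$ up to the height of $y'$ and then move horizontally. Both paths have length $O(|y'-y|)$, and $\varphi\circ T$ is monotone along them. The second path and \eqref{DT} also give
\begin{equation}\label{angles}
|y'-y|\le C\big(|\varphi(y')-\varphi(y)|+|\varphi(Ty')-\varphi(Ty)|\big).
\end{equation}

Put $d_k=x_k'-x_k$ and suppose that $|d_k|\le2\rho$. Then flight $k$ has the same type for $x$ and $x'$. If the flight is exceptional, this is part of the record. Otherwise both flights have length at most $A$ and end with $\cos\varphi\ge1/A$. Each ray then meets the target of the other at nearly the same distance, so the two lengths nearly agree and the targets coincide.

Write $[\,\cdot\,]$ for the entrywise absolute value. Integrating \eqref{DT} gives
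\[
[d_{k+1}]\le\gamma_k[DT(x_k)][d_k].
\]
If moreover $d_k$ is increasing and $|d_{k+1}|\le2\rho$, then $d_{k+1}$ is increasing and
\begin{equation}\label{expand}
[d_{k+1}]\ge\gamma_k^{-1}[DT(x_k)][d_k].
\end{equation}
For an exceptional flight we use the two paths above. As $c_{k+1}'\asymp c_{k+1}$, we can take for $\gamma_k$ a constant independent of $A$. For any other flight the ball of radius $2\rho$ about $x_k$ lies in $\Omega$, and $\gamma_k\to1$ as $\rho\to0$. By \eqref{prodw}, at most $1+C\log(CJ(i,j))/\log A$ of the flights in $[i,j]$ are exceptional. So we can arrange that $\gamma_i\cdots\gamma_{j-1}\le CJ(i,j)^\epsilon$.

This proves (b). It proves (a) up to the first index with $|d_k|>2\rho$, and from there on (a) is trivial because $M$ is bounded.

For (c) we may assume that $i<j$. If $d_j$ is decreasing, apply the time reversal of (b). Otherwise $|\varphi_j'-\varphi_j|\le2\eta$, and by the time reversal of \eqref{angles} it is enough to bound $|d_{j-1}|$. If $d_{j-1}$ is decreasing, use the time reversal of (b) again. If it is increasing, then $|d_{j-1}|\le C|\varphi_j'-\varphi_j|$ by \eqref{expand}.
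\end{proof}

Every vector is increasing or decreasing. Hence, by (b) and its time reversal, two segments with the same record that are $2\rho$-close on $[i,j]$ satisfy
\begin{equation}\label{expansive}
|x_k-x_k'|\le C\Lambda^{-\min(k-i,\,j-k)/2}\qquad(i\le k\le j).
\end{equation}

\section{Regular segments and their concatenation}\label{regular}

Let $p_i$ be the smaller of $\tau_{\min}/2$ and the distance from flight $i$ to the scatterers other than the two that it joins. The \emph{margin} of the flight is
\[
m_i=\frac{\min\{c_i,c_{i+1},p_i\}}{1+\tau_i}.
\]

\begin{defi}
Let $\delta,\epsilon\in(0,1)$. A segment of length $n\ge1$ is \emph{$(\delta,\epsilon)$-regular} if $c_0,c_n\ge\delta$ and
\[
m_i\ge\delta\min\{J(i,n),J(i+1,0)\}^{\epsilon-1}\qquad(0\le i<n).
\]
\end{defi}

The two ends of a regular segment can be moved independently by a definite amount.

\begin{lemma}\label{box}
Given $\delta$ and $\epsilon$, the following holds for all small $\ell>0$, with constants independent of $\ell$. Every $(\delta,\epsilon)$-regular segment $x$ of length $n$ is the member $x(0,0)$ of a smooth family of segments $x(u,v)$, $|u|,|v|\le\ell$, whose first and last $r$-coordinates are $r_0+u$ and $r_n+v$. Their flights have the same types as those of $x$, their numbers $J(0,n)$ are within a factor $2$ of that of $x$, and
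\begin{equation}\label{shadow}
|x_i(u,v)-x_i|\le C\ell c_i\big(\Lambda^{-\epsilon i}+\Lambda^{-\epsilon(n-i)}\big).
\end{equation}
\end{lemma}

\begin{proof}
The map $y\mapsto(r(y),r(T^ny))$ is a local diffeomorphism on the domain of $T^n$, since no entry of $DT^n$ vanishes. We continue its local inverse along the rays of the square $|u|,|v|\le\ell$. The vector $\partial_vx_0$ is vertical, so every $\partial_vx_i$ is increasing. As $\partial_vr_n=1$, we get $|\partial_vx_i|\asymp1/J(i,n)$. In the same way $|\partial_ux_i|\asymp1/J(i,0)$.

Suppose that so far all $J(i,n)$ and $J(i,0)$ have stayed within a factor $2$ of their initial values. Then $x_i$ has moved by at most $C\ell(1/J(i,n)+1/J(i,0))$. Regularity gives $c_i\ge\delta J(i,n)^{\epsilon-1}$ and $c_i\ge\delta J(i,0)^{\epsilon-1}$, so \eqref{shadow} holds. By \eqref{DT}, each entry of $DT(x_i)$ and of its inverse has changed by a factor $1+O(\ell\Lambda^{-\epsilon i}+\ell\Lambda^{-\epsilon(n-i)})$. For small $\ell$ all the numbers $J(i,j)$ have therefore stayed within a factor $3/2$ of their initial values.

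It remains to check that no other scatterer is touched. When $p_i<\tau_{\min}/2$ the distance defining $p_i$ is attained in the interior of the flight. So $p_i$ changes no faster than the flight moves in its normal direction. Under a variation $dx$ this speed is at most $C(1+\tau_i)\min\{|dx_i|,|dx_{i+1}|\}$. Applying this to $\partial_vx$ and to $\partial_ux$, we see that $p_i$ has changed by at most
\[
C\ell(1+\tau_i)\Big(\frac1{J(i,n)}+\frac1{J(i+1,0)}\Big)\le C\ell p_i .
\]
For small $\ell$ the path thus stays in a compact subset of the domain of $T^n$, and it continues to the boundary of the square.
\end{proof}

In the next definition $h$ and $\lambda$ play the roles of entropy and exponent per unit of flow time.

\begin{defi}\label{att}
A triple $(\alpha,h,\lambda)\in\R^d\times\R\times\R$ is \emph{attainable} if for every $\eta>0$ there is $\ell>0$ such that, for every $\ell'>0$ and all sufficiently large $t$, there is a compact set $Q\subset M^*$ with the following property. Every unstable curve of length at least $\ell'$ contains at least $e^{(h-\eta)t}$ disjoint compact arcs $V$, each with an integer $n$ such that $T^jV\subset Q$ for $0\le j<n$, the curve $T^nV$ has length at least $\ell$, and on $V$
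\[
|S_n\tau-t|\le\eta t,\qquad|S_nG-t\alpha|\le\eta t,\qquad\|DT^n\|\le e^{(\lambda+\eta)t}.
\]
\end{defi}

The set of attainable triples is clearly closed. It is also convex: apply the definition for one triple with time $pt$, and then to the resulting curves for another triple with time $(1-p)t$.

\begin{lemma}\label{glue}
Fix $\delta,\epsilon,\rho$. Let $\cE_k$ be non-empty $\rho$-separated families of $(\delta,\epsilon)$-regular segments of lengths $n_k\to\infty$. Suppose that there are numbers $\bar t_k$ such that $\log\#\cE_k\ge\bar t_k(h-o(1))$ and, uniformly on $\cE_k$,
\[
t_{n_k}=\bar t_k(1+o(1)),\qquad S_{n_k}G=\bar t_k(\alpha+o(1)),\qquad\log J(0,n_k)\le\bar t_k(\lambda+o(1)).
\]
Then $(\alpha,h,\lambda)$ is attainable.
\end{lemma}

\begin{proof}
Given $\eta$, take $\ell$ as in Lemma \ref{box}, and so small that the displacement in \eqref{shadow} is less than $\rho/3$. On each flight $\tau$ and $G$ then change by $O(\ell\tau_i)$, which we may assume to be less than $\eta\tau_i/4$.

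Let $U$ be an unstable curve of length at least $\min(\ell,\ell')$, let $x\in\cE_k$, and put $n=n_k$. The curve $S=\{x_0(u,0):|u|\le\ell/2\}$ is stable, because $T^nS$ is vertical. Apply Proposition \ref{cross} to $S$ and the middle third of $U$. We obtain $N$, independent of $U$, $x$ and $k$, and an arc of $U$ whose first $N$ iterates lie in a fixed compact subset of $M^*$. Its image $W$ under $T^N$ meets $S$ and extends a fixed distance on both sides of $S$.

On the set $\{x_0(u,v)\}$ we use the coordinates $(u,v)$. Along $W$ the coordinate $u$ changes at rate at most $1$, while $v$ is monotone and changes at rate $\asymp J(0,n)$. Thus for large $k$ there is a subarc of $W$ in this set on which $v$ runs through $[-\ell,\ell]$. Let $V_x\subset U$ be its preimage. Then $T^{N+n}V_x$ has length at least $\ell$. The arcs $V_x$ are disjoint, since $\cE_k$ is $\rho$-separated.

The first $N$ steps contribute a bounded amount to the time, to the sum of $G$ and to the logarithm of the derivative. Fix $k$ so large that this amount and the errors $o(\bar t_k)$ are small compared with $\eta\bar t_k$. For large $t$, repeating the construction $\lfloor t/\bar t_k\rfloor$ times gives the required arcs.
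\end{proof}

The following lemma relates attainable triples to invariant measures.

\begin{lemma}\label{measures}
\begin{enumerate}
\item[(a)] If $\nu\in\M$ and $\bar\tau=\int\tau\,d\nu$, then $(\alpha(\nu),h(\nu)/\bar\tau,\lambda(\nu)/\bar\tau)$ is attainable.
\item[(b)] If $(\alpha,h,\lambda)$ is attainable and $h,\lambda>0$, then $D(\alpha)\ge h/\lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The margins are bounded below on the support of $\nu$. So for some $\delta$ all segments in the support are $(\delta,1/2)$-regular. Suppose that $\nu$ is ergodic and let $\eta>0$. By Katok's entropy formula \cite{Ka} and the ergodic theorems of Birkhoff and Kingman, there is $\rho>0$ such that for large $n$ we can find $e^{n(h(\nu)-\eta)}$ segments that are $\rho$-separated and have averages and exponents within $o(1)$ of those of $\nu$. Apply Lemma \ref{glue} and let $\eta\to0$. In general, the triple of $\nu$ is a barycentre of the triples of its ergodic components, and the attainable set is closed and convex.

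(b) Fix a small $\eta$, and take $\ell'=\ell$ and a large $t$ in Definition \ref{att}. Applying the definition $m$ times gives $e^{m(h-\eta)t}$ disjoint arcs $V$ in one unstable curve. Their total numbers of collisions are $\asymp mt$, so a proportion at least $1/(Cmt)$ of them share a value $n=n_m$. In each of these arcs choose the point that is mapped to the midpoint of $T^nV$.

These points are $\rho$-separated on $[0,n]$ for some $\rho$ depending only on $Q$ and $\ell$. Indeed, suppose that two of them are $\rho$-close. By induction the arc between them is never cut, and all its iterates up to time $n$ have length at most $C\rho<\ell/2$. The two points then lie in the same $V$.

Average the empirical measures of these points over the first $n_m$ steps. Pass to a subsequence along which the averages converge to a measure $\nu$ and $mt/n_m$ converges to some $\theta>0$. Then $\nu$ is invariant and supported in $Q$, and $|\alpha(\nu)-\alpha|\le C\eta$. Misiurewicz's argument \cite[Theorem 8.6]{Wa} gives $h(\nu)\ge\theta(h-\eta)$. Since $\log\|DT^n\|$ is almost additive by \eqref{mult}, we also have $\lambda(\nu)\le\theta(\lambda+\eta)$. Now let $\eta\to0$.
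\end{proof}

\section{The upper bound in Theorem \ref{main}}\label{upper}

The segments that arise from a level set need not be regular. However, a flight with a small margin ties the future of an orbit to its past, so that the collisions which follow it produce expansion but almost no entropy. We exploit this by passing to a time interval that is extremal for a weighted count. A related principle, that most pieces of an iterated curve are long, is central in \cite{BD1,BD2}.

\begin{prop}\label{trim}
Let $0<s\le1$, $0<\epsilon\le s/8$ and $\beta,\kappa>0$, and take $A,\rho$ as in Lemma \ref{two}. Put
\[
\omega(a,b)=Y(a,b)^{-s}e^{-\beta(t_b-t_a)}.
\]
There are $\delta,\kappa'>0$ such that the following holds for large $n$. Let $\cE$ be a $\rho$-separated family of segments of length $n$ with a common record, and suppose that $\sum_{\cE}\omega(0,n)\ge e^{\kappa n}$. Then there are an interval $[a',b']$ with $b'-a'\ge\kappa'n$ and a subfamily of $\cE$ whose restrictions to $[a',b']$ are $\rho$-separated, are $(\delta,\epsilon)$-regular, and satisfy $\sum Y(a',b')^{-s}\ge1$.
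\end{prop}

\begin{proof}
\emph{Step 1: an extremal interval.} For $I=[a,b]$ put $|I|=b-a+1$. Let $Z(I)$ be the largest value of $\sum\omega(a,b)$ over the subfamilies of $\cE$ that are $\rho$-separated on $I$. Then $Z(I)\le e^{C_1|I|}$ for a constant $C_1$. Put $\vartheta=\frac14\log\Lambda$, and choose $\gamma\in(0,1)$ with $C_1(2^\gamma-1)\le s\vartheta/4$.

Let $I=[a,b]$ maximise $\log Z(I)/|I|^{1-\gamma}$, and put $N=|I|$. The maximum is at least $\kappa n^\gamma/2$. Hence $N\ge2\kappa'n$ for a constant $\kappa'>0$, and $Z(I)\to\infty$ with $n$. By maximality and concavity, any disjoint intervals $I',I''\subset I$ satisfy
\begin{equation}\label{extremal}
Z(I')\le Z(I),\qquad Z(I')Z(I'')\le Z(I)^{2^\gamma}\le Z(I)e^{s\vartheta N/4}.
\end{equation}
Let $\cF$ be a subfamily that realises $Z(I)$. We call $\omega(a,b)$ the \emph{weight} of a member of $\cF$.

\emph{Step 2: small margins carry little weight.} Consider a flight $i<b$ in the right half of $I$, that is, with $2i+1\ge a+b$. Put $H_i=\min\{J(i,b),e^{\vartheta N}\}$, and call $x\in\cF$ \emph{bad at $i$} if $m_i<H_i^{\epsilon-1}$. We claim that the segments bad at $i$ have total weight at most
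\begin{equation}\label{bad}
CZ(I)\big(\Lambda^{-s(b-i)/2}+Ne^{-s\vartheta N/4}\big).
\end{equation}

Let $j$ be the largest index in $[i,b]$ with $J(i,j)\le e^{\vartheta N}$. Let $\cF'$ be the set of segments bad at $i$ with given values of $j$ and of $\lfloor\log H_i\rfloor$. On $\cF'$ we have $H_i\asymp H$ for a fixed number $H$. Because the record is common, we also have $\tau_i=\tau+O(1)$ for a fixed $\tau>0$. By \eqref{mult},
\begin{equation}\label{split}
\omega(a,b)\le C\,\omega(a,i)\,H^{-s}e^{-\beta\tau}\,\omega(j+2,b).
\end{equation}
Here we used that $J(j+1,b)\ge C^{-1}Y(j+2,b)$, and that $J(i,j+1)>e^{\vartheta N}$ when $j<b$. If $j+2>b$, everything that refers to $[j+2,b]$ is omitted.

Repeatedly pick a member of $\cF'$ with largest $\omega(a,i)$ among those that are not $\rho$-close on $[a,i]$ to one already picked. This gives representatives that are $\rho$-separated on $[a,i]$. Each member of $\cF'$ is $\rho$-close on $[a,i]$ to a representative whose $\omega(a,i)$ is at least its own. Do the same on $[j+2,b]$. We now count the members of $\cF'$ with a given pair of representatives.

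For such a member, one of $c_i,c_{i+1},p_i$ is at most $\eta:=C(1+\tau)H^{\epsilon-1}$. Changing $\varphi_i$ by $O(\eta)$ therefore produces either the angle $\pm\pi/2$ or a ray tangent to a scatterer within distance $\tau+O(1)$. For $c_{i+1}$ this follows from \eqref{DT}. For $p_i$ it holds because the nearly missed scatterer is at distance at least $\tau_{\min}$ from the start of the flight. Thus $x_i$ is within vertical distance $O(\eta)$ of one of $O((1+\tau)^2)$ graphs as in Lemma \ref{two}(c).

Since $\Lambda^{-(i-a)/2}\le Ce^{-\vartheta N}\le C\eta$, that lemma shows that the points $x_i$ attached to one graph form a set of diameter $O(\eta)$. Divide this set into $O((1+\tau)^2H^{4\epsilon})$ pieces of diameter at most $C^{-1}H^{-1-\epsilon}$, with $C$ large. By Lemma \ref{two}(a), two segments from the same piece are $\rho$-close on $[i,j]$. They are also $2\rho$-close on $[a,i]$ and on $[j+2,b]$. By \eqref{expansive}, they can be more than $\rho$ apart only at indices within bounded distance of $a$, $i$, $j$ or $b$. As $\cF$ is $\rho$-separated on $I$, each piece accounts for boundedly many segments.

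So at most $C(1+\tau)^4H^{4\epsilon}$ members of $\cF'$ have a given pair of representatives. The factor $e^{-\beta\tau}$ in \eqref{split} absorbs the power of $1+\tau$, and $4\epsilon\le s/2$. Hence the weight of $\cF'$ is at most
\[
CH^{-s/2}Z([a,i])\,Z([j+2,b]).
\]
For $j=b$, use the first inequality in \eqref{extremal} and sum over $\lfloor\log H_i\rfloor\ge(b-i)\log\Lambda-C$. For $j<b$ we have $H\asymp e^{\vartheta N}$; use \eqref{extremal} and sum over $j$. This proves \eqref{bad}.

By time reversal the corresponding estimate holds for flights in the left half of $I$, with $H_i=\min\{J(i+1,a),e^{\vartheta N}\}$. We can therefore fix $R$, independent of $n$, so that for large $n$ the segments which are not bad at any flight between $a'=a+R$ and $b'=b-R$ have total weight at least $Z(I)/2$. Call this family $\cF''$.

\emph{Step 3: removing the ends.} As the record is common and $R$ is fixed, $J(b'-1,b)\asymp B$ on $\cE$ for some number $B$. Split $\cF$ into boundedly many classes whose members are $\rho$-close on $[b',b]$. Each class is $\rho$-separated on $[a,b'-1]$, so
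\[
Z(I)\le CB^{-s}Z([a,b'-1])\le CB^{-s}Z(I).
\]
Thus $B\le C$, which gives $c_{b'}\ge1/C$ and $J(b',b)\le C$. In the same way $c_{a'}\ge1/C$ and $J(a',a)\le C$.

For a flight $i<b'$ in the right half we now have $H_i\le J(i,b)\le CJ(i,b')$ and $H_i\le e^{\vartheta N}\le CJ(i+1,a')$. The left half is symmetric. So the members of $\cF''$ are $(\delta,\epsilon)$-regular on $[a',b']$, with $\delta$ independent of $n$.

Finally, split $\cF''$ into boundedly many classes whose members are $\rho$-close at the $2R$ removed indices. Each class is $\rho$-separated on $[a',b']$. For the heaviest one, $\sum Y(a',b')^{-s}\ge Z(I)/C\ge1$.
\end{proof}

A Borel subset of $M$ of small diameter will be called \emph{$r$-thin} if any two of its points with increasing difference are at distance at most $r$. An $r$-thin subset of an unstable curve has diameter at most $r$. A general $r$-thin set is covered by $O(1/r)$ squares of side $r$, because it meets at most two squares on each rising diagonal of the grid.

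\begin{prop}\label{cover}
Let $0<s<s_1\le1$. Let $\mathfrak m$ be a non-zero finite measure on $M$ that gives every $r$-thin set mass $O(r^{s_1})$. Suppose that $\mathfrak m$-almost every point has an infinite forward orbit with $S_nG/S_n\tau\to\alpha$ and $\sup_nS_n\tau/n<\infty$. Then $(\alpha,s\lambda,\lambda)$ is attainable for some $\lambda>0$.
\end{prop}

\begin{proof}
By Egorov's theorem there are a number $K$ and a set $X$ with $\mathfrak m(X)>0$ on which $c_0\ge1/K$, $t_n\le Kn$ for all $n$, and uniformly
\begin{equation}\label{egorov}
\max_{j\le n}|S_jG-t_j\alpha|=o(n).
\end{equation}
Put $\sigma=(s_1-s)/3$ and $\epsilon=\min(\sigma,s/8)$. Choose $A$ and $\rho$ so that Lemmas \ref{records} and \ref{two} apply.

Consider the segments of length $n$ that start in $X$ and have a given record. Among those not yet $\rho$-close to a chosen one, repeatedly choose one whose $Y(0,n)$ is at most twice the infimum. We obtain a $\rho$-separated family $\cE$. By Lemma \ref{two}(b), the initial points of the segments removed together with $x\in\cE$ form a $CY(0,n)^{\epsilon-1}$-thin set. Hence
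\[
\mathfrak m(X)\le C\sum_{\text{records}}\ \sum_{\cE}Y(0,n)^{-s-2\sigma}.
\]
By Lemma \ref{records}, some record has $\sum_\cE Y(0,n)^{-s-\sigma}\ge1/C$. Put $\kappa=\frac13\sigma\log\Lambda$ and $\beta=\kappa/K$. By \eqref{mult}, this family satisfies the hypothesis of Proposition \ref{trim} for large $n$.

We obtain $\rho$-separated families of $(\delta,\epsilon)$-regular segments, of lengths at least $\kappa'n$, with $\sum Y^{-s}\ge1$. Their durations $t$ are $\asymp n$, and their sums of $G$ are $t\alpha+o(n)$ by \eqref{egorov}. Each family has at most $C^n$ members, so the members with $\log Y=O(n)$ contribute at least half of the sum. Divide these into $O(n^2)$ classes according to $\lfloor t\rfloor$ and $\lfloor\log Y\rfloor$. Some class has at least $Y^s/(Cn^2)$ members. Along a subsequence, $(\log Y)/t$ converges on these classes to some $\lambda\in(0,\infty)$, and Lemma \ref{glue} applies.
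\end{proof}

The hypothesis on $S_n\tau/n$ may fail when $\alpha\in E$. For these values we use orbits that zigzag along a corridor. Orbits of this kind were constructed for a lattice of discs by Chernov and Troubetzkoy \cite{CT}.

\begin{lemma}\label{corridor}
For every corridor $\Gamma$ the triple $(g_\Gamma,0,0)$ is attainable.
\end{lemma}

\begin{proof}
Each side of $\Gamma$ is tangent to a periodic row of scatterers. Choose points of tangency $P_0,\dots,P_n$, alternately on the two sides, so that $P_{i+1}$ is ahead of $P_i$ by
\[
L_i=L\,2^{j(i)}+O(1),\qquad j(i)=\min(i,n-1-i).
\]
Consider polygonal paths $z_0,\dots,z_n$ with $z_0=P_0$ and $z_n=P_n$, whose other vertices $z_i$ lie on the boundary arcs of radius $B/L_i$ about $P_i$. Here $B$ is a large constant and $L$ is a much larger one. Take a shortest such path.

Its unit directions $e_i$ make angles $\asymp1/L_i$ with $\Gamma$, of alternating sign and with constants independent of $B$. So $e_i-e_{i-1}$ has length $\asymp1/L_i$, and it makes an angle $O(1/L_i)$ with the outward normal at $P_i$. At the ends of the arc about $P_i$ the normal has turned by $\asymp B/L_i$. Hence the length of the path decreases when $z_i$ moves from an end towards $P_i$. The minimum is therefore attained in the interior of the arcs, the law of reflection holds, and $c_i\asymp1/L_i$.

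The vertices lie within $O(B^2/L_i^2)$ of the sides of $\Gamma$. So the points of flight $i$ at distance at least $\tau_{\min}/2$ from its ends lie inside $\Gamma$, at distance at least $1/(CL_i)$ from the sides. Thus the path is a billiard segment, and $m_i\ge C^{-1}4^{-j(i)}$.

By \eqref{DT}, for large $L$ both $J(i,n)$ and $J(i+1,0)$ are at least $2^{j(i)^2/2}$. The segment is therefore $(\delta,1/2)$-regular with $\delta$ independent of $n$. Moreover $t_n\asymp2^{n/2}$, $\log J(0,n)=O(n^2)$, and $S_nG=t_ng_\Gamma+O(n)$ by \eqref{Glong}. Apply Lemma \ref{glue} to families with one member.
\end{proof}

Long flights thus change the average at no cost in entropy or exponent. As in \cite[Section 5]{IJ}, this produces a flat piece of the spectrum.

\begin{lemma}\label{flat}
We have $D\ge1$ on $P$.
\end{lemma}

\begin{proof}
Let $0<s<1$. By the ergodic theorem and Proposition \ref{cover} with $\mathfrak m=\mu$, some triple $(\bar g,s\lambda,\lambda)$ with $\lambda>0$ is attainable. By convexity and Lemmas \ref{corridor} and \ref{measures}(b), we have $D\ge s$ at every convex combination of $\bar g$ and the $g_\Gamma$ that gives $\bar g$ positive weight. These combinations are dense in $P$, and $D$ is upper semicontinuous by its definition.
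\end{proof}

We can now show that
\begin{equation}\label{ub}
\dimH L_q(\alpha)\le D(\alpha),\qquad\dimH L(\alpha)\le2+D(\alpha).
\end{equation}
For $\alpha\in E$ this follows from Lemma \ref{flat}. Let $\alpha\notin E$, and let $X_\alpha\subset M$ be the Borel set on which $S_nG/S_n\tau\to\alpha$. By \eqref{distE}, $\sup_nS_n\tau/n<\infty$ on $X_\alpha$.

Suppose that $\dimH L_q(\alpha)>s_1>0$. Then $X_\alpha$ meets some unstable curve in a set of dimension greater than $s_1$. A Frostman measure on that set satisfies the hypothesis of Proposition \ref{cover}, so $D(\alpha)\ge s_1$ by Lemma \ref{measures}(b).

The set $L(\alpha)$ is covered by countably many Lipschitz images of $X_\alpha\times[0,1]$. So if $\dimH L(\alpha)>2+s_1$, then $X_\alpha$ carries a Frostman measure of exponent $1+s_1$. This measure gives $r$-thin sets mass $O(r^{s_1})$, and again $D(\alpha)\ge s_1$. This proves \eqref{ub}.

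\section{The lower bound in Theorem \ref{main}}\label{lower}

We follow a sequence of invariant measures for longer and longer times, as in \cite{GR}.

\begin{lemma}
We have $\dimH L_q(\alpha)\ge D(\alpha)$.
\end{lemma}

\begin{proof}
Let $0<s<D(\alpha)$. By Lemma \ref{measures}(a) there are attainable triples $(\alpha_k,h_k,\lambda_k)$, $k\ge1$, with $\alpha_k\to\alpha$ and $h_k>s\lambda_k>0$. Choose $\eta_k\to0$ with $h_k-\eta_k\ge s(\lambda_k+\eta_k)$, and let $\ell_k$ be given by Definition \ref{att}. Let $U$ be the unstable curve traced at the first collision by a small pencil of rays from $q$, and let $\ell_0$ be its length. The pencil and $U$ are bi-Lipschitz equivalent. Fix times $\bar t_k$ for which the definition applies with $\ell'=\min(\ell_{k-1},\ell_k)$.

Starting from $U$, apply the definition $N_1$ times for the first triple, then $N_2$ times for the second, and so on. In a step for the $k$-th triple, keep exactly $\lceil e^{(h_k-\eta_k)\bar t_k}\rceil$ subarcs of each arc. Let $\mathfrak m$ be the probability measure that gives equal mass to all arcs of one generation. Let $k(j)$ be the index of the triple used in step $j$, and put
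\[
\Sigma_j=\sum_{i\le j}(\lambda_{k(i)}+\eta_{k(i)})\bar t_{k(i)}.
\]
The arcs of generation $j$ are disjoint. They have mass at most $e^{-s\Sigma_j}$ and length at least $\varrho_j=\ell_{k(j)}e^{-\Sigma_j}$. Let the $N_k$ grow so fast that $\Sigma_j\to\infty$, that $\log(1/\varrho_{j+1})/\Sigma_j\to1$, and that the duration of a step is negligible compared with the time already elapsed.

Since $g$ is bounded, every point of the limit set then has time average $\alpha$. Given a small $\varrho$, let $j$ be the largest index with $\varrho\le\varrho_j$. An arc of length $\varrho$ meets at most three arcs of generation $j$, so its mass is at most $3e^{-s\Sigma_j}\le\varrho^{s-o(1)}$. By the mass distribution principle, $\dimH L_q(\alpha)\ge s$.
\end{proof}

The lemma holds for every $q$. When $D(\alpha)>0$, the slicing inequality \cite[Theorem 7.7]{Ma} therefore gives $\dimH L(\alpha)\ge2+D(\alpha)$. We also see that $D\le1$.

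It remains to prove the last assertion of Theorem \ref{main}. We use the argument of \cite[Section 3]{IJ}. Let $\alpha\in\operatorname{int}\cR\setminus E$. The set of averages $\alpha(\nu)$ is convex, so we can fix $\nu_0,\dots,\nu_d\in\M$ whose averages span a simplex with $\alpha$ in its interior. Let $\alpha'$ and $\alpha''$ be within a small distance $\eta$ of $\alpha$, and suppose that $\alpha(\nu)=\alpha'$. By \eqref{distE} we have $\int\tau\,d\nu\le C$. Hence a convex combination of $\nu$ and the $\nu_j$, in which the $\nu_j$ have total weight $O(\eta)$, has average exactly $\alpha''$. As $\lambda(\nu)\ge\log\Lambda$, its ratio of entropy to exponent is at least $(1-O(\eta))h(\nu)/\lambda(\nu)$. So the supremum over measures with a prescribed average is continuous at $\alpha$, and consequently equals $D(\alpha)$. This completes the proof of Theorem \ref{main}.

\section{Discontinuities of the spectrum: proof of Theorem \ref{shape}}\label{jump}

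The key point in the next lemma is that the inequality for the corridors need not be strict.

\begin{lemma}\label{gap}
Let $\xi:\R^d\to\R$ be an affine function with $\xi(\bar g)<0$ and $\xi(g_\Gamma)\le0$ for every corridor $\Gamma$. Then
\[
D_\xi:=\sup\Big\{\frac{h(\nu)}{\lambda(\nu)}:\nu\in\M,\ \xi(\alpha(\nu))>0\Big\}<1.
\]
\end{lemma}

\begin{proof}
The function $\phi=\tau\,\xi(G/\tau)$ is continuous on $M^*$ and has $\int\phi\,d\mu<0$. By \eqref{Glong} it is bounded above. Its upper semicontinuous extension to $M$ is a decreasing limit of Lipschitz functions, so there is a Lipschitz $f\ge\phi$ with $\int f\,d\mu<0$. By Proposition \ref{ld} there are $z,e_0>0$ such that $\int e^{zS_nf}\,d\mu\le Ce^{-e_0n}$ for all $n$.

We claim that every $\nu\in\M$ satisfies
\begin{equation}\label{first}
h(\nu)-\lambda(\nu)+z\int f\,d\nu\le-e_0.
\end{equation}
We may assume that $\nu$ is ergodic. Take $e^{n(h(\nu)-\eta)}$ separated typical segments, as in the proof of Lemma \ref{measures}(a). For small $\ell$, the sets $\{x_0(u,v)\}$ given by Lemma \ref{box} are disjoint. Each has $\mu$-measure at least $1/(CJ(0,n))$, and by \eqref{shadow} the sum $S_nf$ varies on it by $O(1)$. Integrating $e^{zS_nf}$ over their union proves \eqref{first}.

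We claim next that, for a constant $C_2>0$ independent of $\nu\in\M$,
\begin{equation}\label{second}
h(\nu)\le\tfrac34\lambda(\nu)+C_2.
\end{equation}
Take $A$ and $\rho$ from Lemma \ref{two} with $\epsilon=1/2$. Let $\mathcal A$ be the partition of $M^*$ with one element for each entry and one for the flights that are not exceptional. By \eqref{expansive}, its join with a finite partition of diameter less than $\rho$ is a generator. Hence $h(\nu)\le H_\nu(\mathcal A)+C$.

Put $\psi=\tau_0/\sqrt{c_0c_1}$, regarded as a function on $M^*$. By Proposition \ref{long},
\[
\sum_{B\in\mathcal A}\sup_B\psi^{-3/4}\le C\sum_{m\ge1}m^{-9/8}<\infty.
\]
Jensen's inequality now gives $H_\nu(\mathcal A)\le\frac34\int\log\psi\,d\nu+C$. By invariance and \eqref{DT}, we have $\int\log\psi\,d\nu=\int\log(\tau_0/c_1)\,d\nu\le\lambda(\nu)+C$. This proves \eqref{second}.

If $\xi(\alpha(\nu))>0$ then $\int f\,d\nu>0$, and \eqref{first} gives $h(\nu)\le\lambda(\nu)-e_0$. Use this when $\lambda(\nu)\le8C_2$, and use \eqref{second} otherwise. We obtain $D_\xi\le\max\{1-e_0/(8C_2),\,7/8\}$.
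\end{proof}

\begin{proof}[Proof of Theorem \ref{shape}]
We know that $D=1$ on $P$. If $\alpha\notin P$, there is an affine function $\xi$ that is negative on $P$ and positive at $\alpha$. Then $D(\alpha)\le D_\xi<1$. This proves (1).

For (2), write $F^+=\{\xi>0\}$ with $\xi$ affine, and put $D_F=D_\xi$. By Lemma \ref{gap}, $D\le D_F<1$ on $F^+$.

The averages of the convex combinations of two measures fill the segment between their averages, and the ratio $h/\lambda$ of a combination is at least the smaller of the two ratios. Hence the sets $\{D\ge s\}$ are convex. So if $\alpha(\nu)\in F^+$, then $D\ge h(\nu)/\lambda(\nu)$ on the convex hull of $F$ and $\alpha(\nu)$. This hull contains every point of $F^+$ that is close enough to a given point in the relative interior of $F$. Taking the supremum over $\nu$ shows that the limit is $D_F$.

Finally, if $F^+$ meets $\cR$, then $\alpha(\nu)\in F^+$ for some $\nu\in\M$. Since $D(\bar g)=1$, some measure in $\M$ has positive entropy. Combining $\nu$ with a small amount of that measure shows that $D_F>0$.
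\end{proof}

\section{The spectrum of velocities}\label{example}

We now prove Corollary \ref{velocity}. For $g(q,u)=u$ we have $\bar g=0$, and $g_\Gamma$ is the direction of $\Gamma$. If there are two non-parallel corridors, then $P$ is a centrally symmetric polygon with $0$ in its interior. Theorem \ref{shape} applies to each of its finitely many edges $F$, and we take $D_*=\max_FD_F$.

Consider discs of radius $a=0.36$ centred on $\Z^2$. There is a corridor parallel to a primitive integer vector $k$ exactly when $2a|k|<1$. As $2a\sqrt2>1$, we get $P=\{|v_1|+|v_2|\le1\}$. By Theorem \ref{shape} and symmetry, it is enough to find an orbit that is periodic modulo $\Z^2$, has no tangencies, and has velocity with $v_1+v_2>1$.

By the intermediate value theorem there is an angle $\beta$ between $17^\circ$ and $18^\circ$ with
\[
\tan(45^\circ-2\beta)=\frac{1-2a\cos\beta}{2-2a\sin\beta}.
\]
Indeed, on this range the left side decreases from more than $0.19$ to less than $0.16$, while the right side stays between $0.17$ and $0.18$. Put
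\[
z_0=(-a\sin\beta,\ a\cos\beta),\quad z_1=(1-a\cos\beta,\ 1+a\sin\beta),\quad z_2=(a\cos\beta,\ 3-a\sin\beta).
\]
These points lie on the discs centred at $(0,0)$, $(1,1)$ and $(0,3)$.

The flight $z_0z_1$ has direction $45^\circ$, the flight $z_1z_2$ has direction $135^\circ-2\beta$, and the outward normal at $z_1$ has direction $180^\circ-\beta$. So the law of reflection holds at $z_1$. The first flight stays at distance more than $0.38$ from all other centres, and the second at distance more than $0.49$. Their lengths are less than $1.09$ and $1.82$ respectively.

The reflection in the line $x+y=1$ exchanges $z_0$ and $z_1$, and the half-turn about $(1/2,2)$ exchanges $z_1$ and $z_2$. Both preserve the configuration of discs. Together they extend $z_0z_1z_2$ to a trajectory that advances by $(3,3)$ every four flights, in a time less than $5.82$. Its velocity satisfies $v_1+v_2>6/5.82>1$, as required.

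\end{document}
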